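# Beyond the square-root barrier for the parity of the partition function

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $p(n)$ be the partition function. Parkin and Shanks conjectured in 1967 that $p(n)$ is odd half of the time. Lower bounds have remained near $\sqrt X$, the number of terms of a theta series. The best results I know, quoted from memory, are these.

* $p(n)$ is odd for $\gg \sqrt X/\log\log X$ integers $n\le X$. This is due to Bellaïche, Green and Soundararajan [BGS], whose bound applies to weakly holomorphic forms of half-integral weight modulo any prime.
* $p(n)$ is even for $\gg\sqrt X\log\log X$ integers $n\le X$ (Bellaïche and Nicolas [BN]).
* For a prime $\ell\ge5$, there are $\gg\sqrt X/\log X$ imaginary quadratic fields with discriminant above $-X$ and class number prime to $\ell$ (Kohnen and Ono [KO]).

Serre [NRS, appendix] proved that the number of even values divided by $\sqrt X$ tends to infinity. To my knowledge the same question for odd values has remained open. We settle it, and we exceed $\sqrt X(\log X)^B$ for every $B$ and for both parities.

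Throughout, fix any $0<c<(\log 2)/8$ and put
$$E_c(X)=\exp\left(\frac{c\log X}{\log\log X}\right).$$

**Theorem 1.** *Let $\ell$ be a prime and $r$ an integer. For all large $X$,*
$$\#\{n\le X: p(n)\not\equiv r \pmod \ell\}\ \ge\ \sqrt X\,E_c(X).$$
*In particular, this bounds below both the number of odd values and the number of even values. For $\ell\in\{2,3\}$ and $r=0$, the bound also holds with $n$ restricted to any fixed arithmetic progression.*

**Theorem 2.** *Let $f=\sum a(n)q^n\in\mathbb Z((q))$ be a weakly holomorphic modular form of weight in $\frac12+\mathbb Z$ on some $\Gamma_1(N)$. Let $\ell$ be a prime such that $\ell\nmid a(n)$ for some $n<0$. Then, for all large $X$,*
$$\#\{1\le n\le X:\ell\nmid a(n)\}\ge \sqrt X\,E_c(X).$$

**Theorem 3.** *Let $\ell\ge5$ be prime. Let $\mathcal D$ be the set of squarefree $D\geq 1$ such that $\mathbb Q(\sqrt{-D})$ has class number prime to $\ell$. For all large $X$,*
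$$\sum_{D\in\mathcal D,\ D\le X}D^{-1/2}\ge E_c(X).$$
*Consequently $\#(\mathcal D\cap[1,X])\ge\sqrt X\,E_c(X)$ for arbitrarily large $X$.*

I do not prove the Parkin–Shanks conjecture, or a bound $X^{1/2+\delta}$. Theorem 3 improves the Kohnen–Ono count only along an unbounded sequence of $X$.

### The idea and related work

Achimescu and Saha [AS], following Serre and Stark, exploit the fact that operators in half-integral weight detect square classes. The shift $f(z)\mapsto f(pz)$ introduces a quadratic character [AS, Lemma 4.1], and the Hecke operators see the symbols $(\frac np)$ of the Fourier index. For an eigenform of weight $1/2$, only one pattern of these symbols can occur. This confines its support to one square class [AS, Theorem 3.1].

The same character and symbols appear in our argument. Given $\omega$ primes, the quadratic character makes each of the $2^\omega$ sign patterns modular on its own. A determinant argument shows that each pattern that occurs contributes about $2^{-\omega/2}\sqrt X$ nonzero coefficients, up to logarithms. A pole forces every pattern to occur, so we gain $2^{\omega/2}$.

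Square-class arguments modulo $\ell$ appear in work of Bruinier, of Radu, and of Ahlgren, Beckwith and Raum. Lemma 1 is essentially Radu's argument, and the splitting in Lemma 2 is classical. The determinant is in the spirit of the Wronskians of Stöhr and Voloch.

## 2. Set-up and the main criterion

Write $e(z)=e^{2\pi iz}$, $q=e(z)$ and $\theta=\sum_{n\in\mathbb Z}q^{n^2}$. The function $\theta$ has no zeros on the upper half-plane $\mathbb H$. For $\gamma=\begin{pmatrix}\alpha&\beta\\ \nu&\delta\end{pmatrix}\in\Gamma_1(4)$ we have [Sh]
$$\Theta(\gamma,z):=\frac{\theta(\gamma z)}{\theta(z)}=\Big(\frac\nu\delta\Big)(\nu z+\delta)^{1/2}.$$

Let $\kappa$ be odd. A *form* of weight $k=\kappa/2$ and level $N$ is a holomorphic function on $\mathbb H$, meromorphic at the cusps, such that $f(\gamma z)=\Theta(\gamma,z)^\kappa f(z)$ for all $\gamma\in\Gamma_1(N)$.

Fix a prime $\ell$ and a form $f=\sum a(n)q^n$ with integer coefficients. Enlarge $N$ so that $8\mid N$, and so that $5\mid N$ if $\ell=2$. Choose $h\ge1$ such that $f\Delta^h$ is holomorphic at all cusps. Put
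$$A=\{n\in\mathbb Z:\ell\nmid a(n)\}\subset[-h,\infty).$$
In §§3–5, constants depend only on $f,N,\ell$.

Call $m$ *admissible* if it is squarefree, prime to $\ell$, and all its prime factors are $1$ modulo $N$. Put $\psi(m)=\prod_{p\mid m}(p+1)$. A *pattern* modulo $m$ is a vector of signs $\sigma=(\sigma_p)_{p\mid m}$. An integer $n$ *has pattern* $\sigma$ if $(\frac np)=\sigma_p$ for all $p\mid m$.

**Theorem 4.** *Let $\mathcal P$ be the set of primes other than $\ell$ in a reduced residue class contained in $1+N\mathbb Z$. Let $\Lambda$ be a power of $\ell$. Suppose that, for each squarefree product $m$ of primes in $\mathcal P$, every pattern modulo $m$ is attained by some $n\in A$ with $\Lambda\nmid n$. Then $\#(A\cap[1,X])\ge\sqrt X\,E_c(X)$ for all large $X$.*

The proof uses two groups of standard facts.

**(F1)** The diamond operators preserve the holomorphic forms of integral weight $w$ on $\Gamma_1(N')$ that have integer coefficients [DI, §12]. If such a form is nonzero modulo $\ell$, it has a coefficient prime to $\ell$ of index at most $wN'^2/12$ (Sturm's bound).

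**(F2)** Fix a valuation ring $\mathcal O\subset\overline{\mathbb Q}$ above $\ell$, with residue field $\mathbb F=\overline{\mathbb F}_\ell$. Bars denote reduction. For admissible $M$, put
$$\Gamma_M=\Gamma_1(N)\cap\Gamma(M),\qquad G=\Gamma_1(N)/\Gamma_M=\mathrm{SL}_2(\mathbb Z/M).$$
Let $Y_M/\mathcal O$ classify elliptic curves with an embedding of $\mu_N$ and a basis of the $M$-torsion with fixed Weil pairing. The following hold, including when $\ell\mid N$ ([K1, Ch. II], [KM, Chs. 10 and 12]).

* $Y_M$ is a smooth affine curve with irreducible fibres, and $Y_M(\mathbb C)=\Gamma_M\backslash\mathbb H$.
* $Y_M\to Y_1$ is finite étale and Galois with group $G$.
* $\mathcal O[Y_M]$ consists of the modular functions for $\Gamma_M$ that are holomorphic on $\mathbb H$ and have expansion in $\mathcal O((q^{1/M}))$.
* The $q$-expansion embeds the function field $K$ of the special fibre of $Y_M$ in $\mathbb F((q^{1/M}))$.

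Write $K_1\subset\mathbb F((q))$ for the function field when $M=1$.

The extension $K/K_1$ is everywhere tamely ramified. Indeed, the universal elliptic curve over $K_1$ has a rational point of order $5$ or $8$, prime to $\ell$. It is therefore semistable at every place. Hence inertia acts on its $M$-torsion through a group of order dividing $M$.

## 3. Coefficients in residue classes

**Lemma 1.** *The series $f_{r,t}=\sum_{n\equiv r\ (t)}a(n)q^n$ is a form of level $Nt^2$. If the class $r\bmod t$ meets $A$, then:*

1. *so does $r\alpha^2\bmod t$, for every $\alpha\equiv1\pmod N$ prime to $t$;*
2. *the least element of $A$ in the class $r \bmod t$ is $O(t^6)$.*

*Proof.* Take $\gamma\in\Gamma_1(N)$ with $Nt^2\mid\nu$. For $x\in\mathbb Z$, the matrix
$$\begin{pmatrix}1&x/t\\0&1\end{pmatrix}\gamma\begin{pmatrix}1&-\delta^2x/t\\0&1\end{pmatrix}$$
lies in $\Gamma_1(N)$ and has bottom row $(\nu,\ \delta-\nu\delta^2x/t)$. Its quadratic symbol equals that of $\gamma$, because for $\nu\ne0$ the conductor of $\mathbb Q(\sqrt\nu)$ divides $\nu/t^2$. Thus
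$$f(\gamma z+x/t)=\Theta(\gamma,z)^\kappa f(z+\delta^2x/t).$$
Averaging against $e(-rx/t)$ gives
$$f_{r,t}(\gamma z)=\Theta(\gamma,z)^\kappa f_{r\alpha^2,t}(z).$$
This proves the claim about the level. Every $\alpha$ as in (1) is the upper left entry of such a $\gamma$.

The quotient $\Delta(z)^{t^2}/\Delta(z+x/t)$ is holomorphic at every cusp, since $z\mapsto z+x/t$ is given by an integer matrix of determinant $t^2$. Hence $g_r=f_{r,t}\,\theta\Delta^{ht^2}$ is a holomorphic form of integral weight $O(t^2)$ on $\Gamma_1(Nt^2)$. A diamond operator carries $g_{r\alpha^2}$ to $g_r$. Both assertions now follow from (F1). ∎

## 4. Each pattern is modular

Fix an admissible $M$. Let $I_M$ be the $\mathcal O$-module generated by symbols $[x]$, for primitive rows $x\in(\mathbb Z/M)^2$, subject to $[sx]=(\frac sM)[x]$ for units $s$. It is free of rank $\psi(M)$, and $G$ acts by right multiplication. By the Chinese remainder theorem, $I_M=\bigotimes_{p\mid M}I_p$.

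Define additive characters $\mathbf e_p$ of $\mathbb F_p$ by $e(b/M)=\prod_{p\mid M}\mathbf e_p(b)$. Their Gauss sums are
$$\mathfrak g_p=\sum_b\Big(\frac bp\Big)\mathbf e_p(b)=\Big(\frac{M/p}p\Big)\sqrt p\ \in\mathcal O^\times.$$
Since $p$ is a unit, $I_p$ has the basis
$$v_\infty=[0,1],\qquad v_r=\sum_{b\in\mathbb F_p}\mathbf e_p(-rb)[1,b]\quad(r\in\mathbb F_p).$$
Let $I_p^\pm$ be the span of the $(p-1)/2$ *regular* vectors $v_r$ with $(\frac rp)=\pm1$, together with
$$v^\pm=v_0\pm\mathfrak g_pv_\infty .$$

**Lemma 2.** *$I_p^\pm$ is stable under $\mathrm{SL}_2(\mathbb F_p)$. Its regular vectors generate it as a module over $\mathcal O[\mathrm{SL}_2(\mathbb F_p)]$.*

*Proof.* The operator
$$J[x]=\sum_{x'\in\mathbb P^1(\mathbb F_p)}\Big(\frac{\det(x,x')}p\Big)[x']$$
is well defined and commutes with the group. Since $p\equiv1\pmod4$, direct calculation gives
$$Jv_r=\Big(\frac rp\Big)\mathfrak g_pv_r\quad(r\in\mathbb F_p^\times),\qquad Jv_0=pv_\infty,\qquad Jv_\infty=v_0.$$
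So $I_p^\pm=\ker(J\mp\mathfrak g_p)$, which is stable.

If $v_r$ is regular, the coefficient of $v_\infty$ in $v_r\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ is $1$. The coefficient of $v^\pm$ in this vector is therefore a unit, which proves the second claim. ∎

This argument takes place over $\mathcal O$ and does not require $2$ to be a unit.

Now put $u(z)=f(Mz)/\theta(z)^\kappa$. Because $\kappa$ is odd, the formula for $\Theta$ gives
$$u\circ\gamma=\Big(\frac\delta M\Big)u\qquad\text{for }\gamma\in\Gamma_1(N)\cap\Gamma_0(M).$$
We can therefore define a $G$-equivariant linear map $\Phi$ on $I_M$ by $\Phi[x]=u\circ\gamma$, where $\gamma\in\Gamma_1(N)$ has bottom row congruent to $x$ modulo $M$.

For $DD'=M$ and $b\bmod D$, let $x_{D,b}$ be congruent to $(1,b)$ modulo $D$ and to $(0,1)$ modulo $D'$. These rows represent $\mathbb P^1(\mathbb Z/M)$.

**Lemma 3.** *The map $\Phi$ takes values in $\mathcal O[Y_M]$, and*
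$$\Phi[x_{D,b}]=\Big(\frac D{D'}\Big)D^{-k}\,\theta^{-\kappa}f\Big(\frac{D'(z+b)}D\Big),\tag{1}$$
$$\Phi\Big(\bigotimes_{p\mid M}v_{r}\Big)=M^{1-k}\,\theta^{-\kappa}\sum_{n\equiv r\ (M)}a(n)q^{n/M}\qquad(r\in\mathbb Z),\tag{2}$$
$$\Phi\Big(\bigotimes_{p\mid M}v^{\sigma_p}\Big)=\sqrt M\,\theta^{-\kappa}S_\sigma,\tag{3}$$
*where*
$$S_\sigma=\sum_{DD'=M}\Big(\prod_{p\mid D'}\sigma_p\Big)D^{1/2-k}\sum_n a(Dn)q^{D'n}.$$

*Proof.* Choose $\gamma\in\Gamma_1(N)$ with positive bottom row $(\nu,\delta)\equiv x_{D,0}$. Then
$$M\gamma z=\gamma'(D'z/D),\qquad \gamma'=\begin{pmatrix}D\alpha&D'\beta\\ \nu/D'&\delta/D\end{pmatrix}\in\Gamma_1(N).$$
By quadratic reciprocity,
$$\frac{\Theta(\gamma',D'z/D)}{\Theta(\gamma,z)}=\Big(\frac{D'}{\delta/D}\Big)\Big(\frac\nu D\Big)D^{-1/2}=\Big(\frac D{D'}\Big)D^{-1/2}.$$
This proves (1) for $b=0$, and translating $z$ gives the general case. Integrality follows from (1) and (F2).

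For (2), take $D=M$ in (1) and sum against $e(-rb/M)$. For (3), expand the tensor as
$$\sum_{DD'=M}\ \prod_{p\mid D'}(\sigma_p\mathfrak g_p)\sum_{b\bmod D}[x_{D,b}],$$
and use $\prod_{p\mid D'}\mathfrak g_p=(\frac D{D'})\sqrt{D'}$, which again follows from reciprocity. ∎

**Lemma 4.** *If $S_\sigma\not\equiv0\pmod\ell$, then some element of $A$ has pattern $\sigma$.*

*Proof.* Otherwise, by (2), $\bar\Phi$ kills every tensor of regular vectors in $\bigotimes I_p^{\sigma_p}$. Its kernel is stable under $G=\prod\mathrm{SL}_2(\mathbb F_p)$ by (F2). By Lemma 2 it kills the whole tensor product, contradicting (3). ∎

For comparison, when $f=\theta$ the series $S_\sigma$ vanishes unless every $\sigma_p=1$. This is the single pattern of the Serre–Stark situation.

## 5. The determinant argument

Let $L$ be a power of $\ell$, and let $K^L$ be the field of $L$-th powers in $K$. Put $\tau=1/j=q+\cdots\in K_1$.

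The order of $\tau$ in $q^{1/M}$ is prime to $\ell$, so $1,\tau,\dots,\tau^{L-1}$ are independent over $K^L$. As $[K:K^L]=L$, each $g\in K$ has a unique expression
$$g=\sum_{b=0}^{L-1}\lambda_b(g)\tau^b,\qquad\lambda_b(g)\in K^L.$$
The maps $\lambda_b$ are $\mathbb F$-linear and commute with $G$.

Let $\Sigma$ consist of the places of $K_1$ that do not lie on the special fibre of $Y_1$, together with the zeros and poles of $\tau$ and $d\tau$. This finite set is independent of $M$ and $L$.

Normalize each valuation $w$ of $K$ to extend the integer-normalized valuation of $K_1$ below it, and let $e_w$ be its ramification index. One such valuation is $\operatorname{ord}_q$, which lies above a place $\infty\in\Sigma$.

**Lemma 5.** *If $w$ lies above $\Sigma$, then $w(\lambda_b g)\ge w(g)-C_1L$. At every other $w$, the maps $\lambda_b$ preserve regularity.*

*Proof.* Put $\partial=\tau\,d/d\tau$ and write $g=\sum_{b<\ell}g_b^\ell\tau^b$. Then
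$$g_b^\ell\tau^b=\big(1-(\partial-b)^{\ell-1}\big)g.\tag{4}$$
Fix a uniformizer $s\in K_1$ at each place of $\Sigma$. By tameness, the completion at any $w$ above that place is $\mathbb F((s^{1/e_w}))$ with $\ell\nmid e_w$. So $s\,d/ds$ does not lower $w$.

The derivation $\partial$ is a fixed $K_1$-multiple of $s\,d/ds$. Hence (4) gives $w(g_b)\ge(w(g)-C_1)/\ell$, with $C_1$ independent of $M$.

If $L=\ell^i$, each $\lambda_b(g)$ is obtained by applying $i$ operations of the form $g\mapsto g_{b'}$ and taking the $L$-th power. The bound follows because $\sum_{i\ge1}\ell^{-i}\le1$.

Outside $\Sigma$, the cover is unramified, $\tau$ is a unit, and $d\tau$ does not vanish. There $\partial$ preserves the local ring, and (4) gives the second claim. ∎

**Lemma 6.** *The polar divisor of each $\bar\Phi[x]$ has degree $O(|G|)$.*

*Proof.* These functions are conjugates of $\bar u$. We have
$$u^2=\frac{(f\Delta^h)(Mz)^2\ \theta(z)^{2|\kappa|-2\kappa}}{\Delta(Mz)^{2h}\ \theta(z)^{2|\kappa|}},$$
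a quotient of holomorphic forms of weight $24h+|\kappa|$ on $\Gamma_M$. The valence formula gives $\deg u=O(|G|)$.

We may assume $\bar u$ is nonconstant. Choose a basis of $K$ over $\mathbb F(\bar u)$ consisting of reductions of elements of $\mathcal O[Y_M]$. Those elements are independent over $\overline{\mathbb Q}(u)$: a relation could be cleared of denominators, scaled to have coefficients in $\mathcal O$ with one a unit, and reduced. Thus $\deg\bar u\le\deg u$. ∎

For admissible $m$, put
$$d=\prod_{p\mid m}\frac{p-1}2,\qquad d^+=\prod_{p\mid m}\frac{p+1}2.$$
The next proposition turns elements of $A$ that are in general position, however large, into small elements of $A$.

**Proposition 7.** *Let $M=mP$ be admissible with $P$ prime, and let $\sigma$ be a pattern modulo $m$. Suppose that $n_1,\dots,n_\rho\in A$ have pattern $\sigma$ and are distinct modulo $P$. Suppose also that each $n_i$ is the least element of $A$ in its class modulo $mL$, and that*
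$$(d^+-d)L+1\le\rho/4.$$
*Then $A$ contains at least $\rho/2$ integers of pattern $\sigma$ that are at most*
$$C_2M\big(L+m+\psi(M)/\rho\big).$$

*Proof.* The module $\bigotimes_{p\mid m}I_p^{\sigma_p}$ has a tensor basis of size $d^+$. Call a basis vector regular if all its factors are regular. There are $d$ such vectors.

Form the matrix
$$\mathcal B=\big(\lambda_b\bar\Phi(v\otimes y)\big)_{v,\ (y,b)}.$$
Its rows are indexed by the basis $\{v_r\}\cup\{v_\infty\}$ of $I_P$. Its columns are indexed by pairs $(y,b)$, with $y$ in the tensor basis and $0\le b<L$.

**Step 1: $\mathcal B$ has rank at least $\rho$.**

The entries lie in $K^L$. Suppose the rows $v_{n_i}$ satisfy a relation with coefficients $t_i\in K^L\subset\mathbb F((q^{L/M}))$. Multiplying by $\tau^b$ and summing over $b$ gives
$$\sum_i t_i\,\bar\Phi(v_{n_i}\otimes y)=0\quad\text{for every }y.$$
Take $y=\bigotimes_{p\mid m}v_{n_j}$ and apply (2). Cancel the common factor $M^{1-k}\theta^{-\kappa}$, and keep the terms $q^{n/M}$ with $n\equiv n_j\pmod L$. This gives $\sum_it_iF_{ij}=0$ for every $j$, where
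$$F_{ij}=\sum_{\substack{n\equiv n_i\ (P)\\ n\equiv n_j\ (mL)}}\overline{a(n)}\,q^{n/M}.$$
In column $j$, the diagonal entry has order $n_j/M$ and every other entry has strictly larger order. Hence $\det(F_{ij})\ne0$, and all $t_i$ vanish.

**Step 2: some $\rho\times\rho$ minor has small order at $\infty$.**

Let $W$ be the $\mathbb F$-span of the $\rho\times\rho$ minors. By Step 1, $W\neq0$. By the Cauchy–Binet formula, $W$ is unchanged by constant invertible row and column operations. By Lemma 2, $G$ acts on $\mathcal B$ through such operations, so $W$ is $G$-stable. Therefore
$$w(W):=\min_{g\in W}w(g)$$
has the same value at all places above $\infty$.

Put
$$\mu(w)=\sum_{x\in\mathbb P^1(\mathbb Z/M)}\max\big(0,-w(\bar\Phi[x])\big).$$
Lemma 6 gives $\sum_we_w\mu(w)\ll\psi(M)|G|$.

To bound the poles of $W$, change to the row basis $[x']$, $x'\in\mathbb P^1(\mathbb F_P)$. Row $x'$ involves only those $\bar\Phi[x]$ with $x$ above $x'$. Each term of a minor uses each row at most once. Lemma 5 therefore gives
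$$w(W)\ge-\mu(w)-C_1\rho L$$
above $\Sigma$, and $w(W)\ge0$ elsewhere.

Take $0\ne g\in W$. Its divisor has degree zero, and the $e_w$ above any place of $K_1$ sum to $|G|$. Hence
$$0=\sum_we_ww(g)\ \ge\ |G|\operatorname{ord}_q(W)-O\big(|G|(\psi(M)+\rho L)\big).$$
So some $\rho\times\rho$ minor of the original matrix $\mathcal B$ has order at most $O(\psi(M)+\rho L)$.

**Step 3: reading off coefficients.**

Some term in the expansion of that minor satisfies the same upper bound. It is a product of $\rho$ entries $\lambda_{b_i}\bar\Phi(v^{(i)}\otimes y_i)$ in distinct rows and distinct columns. Put $o_i=\operatorname{ord}_q\bar\Phi(v^{(i)}\otimes y_i)$. By Lemma 5,
$$\sum_i o_i\le O(\psi(M)+\rho L).$$

By (1), $o_i\ge-hm$ unless $v^{(i)}=v_\infty$. That exception occurs at most once, and then $o_i\ge-hM$. Therefore
$$\sum_i\max(o_i,0)\le C_3\big(\psi(M)+\rho L+\rho m\big).$$

Discard the indices with $o_i>4C_3(L+m+\psi(M)/\rho)$. There are at most $\rho/4$ of them. Also discard those with $v^{(i)}=v_\infty$ or with $y_i$ not regular. There are at most $1+(d^+-d)L\le\rho/4$ of these.

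For each remaining index, (2) shows that $Mo_i$ is an element of $A$ with pattern $\sigma$. These elements are distinct modulo $P$, because the rows are distinct. ∎

## 6. Proof of Theorem 4

Fix $0<\xi<1/4$ and let $X$ be large. Constants may now also depend on $\xi$, $\mathcal P$ and $\Lambda$, but never on the pattern.

**Parameters.** Put $T=\log X\cdot\log\log X$. By the prime number theorem for progressions, $(T,2T]$ contains $\gg\log X$ primes of $\mathcal P$. Let $m$ be a product of
$$\omega=\lfloor\xi\log X/\log\log X\rfloor$$
of them. Then $m=X^{\xi+o(1)}$ and $\sum_{p\mid m}1/p\to0$. So $\psi(m)\sim m$ and $d^+\sim d\sim m/2^\omega$.

Let $L$ be the largest power of $\ell$ such that
$$mL\le\frac{2^{\omega/2}\sqrt X}{\log X}.\tag{5}$$
Then $L=X^{1/2-\xi+o(1)}$, and in particular $L\ge m\log X$.

**Many classes meet $A$.** Fix a pattern $\sigma$ modulo $m$, and choose $n_*\in A$ with that pattern and $\Lambda\nmid n_*$. By Lemma 1, $A$ meets every class $n_*\alpha^2\bmod mL$ with $\alpha\equiv1\pmod N$ and $\gcd(\alpha,m\ell)=1$.

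Modulo $m$, this gives all $d$ classes of pattern $\sigma$. Independently, $\alpha$ takes at least $L/(2N)$ values modulo $L$. On these values squaring is at most four-to-one, and multiplication by $n_*$ is at most $\Lambda$-to-one. So $A$ meets at least
$$R=\left\lceil \frac{dL}{8N\Lambda}\right\rceil$$
classes modulo $mL$ of pattern $\sigma$.

Let $n_1,\dots,n_R$ be the least elements of $A$ in $R$ such classes. By Lemma 1 they are $O((mL)^6)$, so $0<|n_i-n_j|\le X^4$ for $i\ne j$.

**Choosing $P$.** Put $Z=8NR\log X$. For a prime $P$, let $s(P)$ count the pairs $i<j$ with $P\mid n_i-n_j$. Then
$$\sum_Ps(P)\log P\le2R^2\log X,$$
whereas
$$\sum_{\substack{Z<P\le2Z\\P\equiv1\ (N)}}\log P\ge\frac Z{2N}=4R\log X.$$
Some prime $P$ in the second sum therefore has $s(P)\le R/2$. We can thus select $\rho=\lceil R/2\rceil$ of the $n_i$ that are distinct modulo $P$. Since $P>L>m$, the integer $M=mP$ is admissible.

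**Counting.** We have $\rho\asymp dL$ and $(d^+-d)L=o(dL)$, so Proposition 7 applies. Also $P\ll\rho\log X$, so $\psi(M)/\rho\ll m\log X\le L$. We obtain $\gg dL$ elements of $A$ with pattern $\sigma$, each bounded above by a constant times
$$mPL\ \ll\ 2^{-\omega}m^2L^2\log X\ \le\ X/\log X.$$
For large $X$, all of them are at most $X$.

Different patterns give disjoint sets, and $A$ has only $O(1)$ nonpositive elements. Summing over the $2^\omega$ patterns and using the maximality of $L$ in (5),
$$\#(A\cap[1,X])\gg2^\omega dL\gg mL\gg\frac{2^{\omega/2}\sqrt X}{\log X}.$$
The last expression equals
$$\sqrt X\exp\left(\Big(\frac{\xi\log2}2+o(1)\Big)\frac{\log X}{\log\log X}\right).$$
Choosing $\xi$ close enough to $1/4$ proves the theorem. ∎

## 7. Proofs of Theorems 1–3

Since $c$ ranges over an open interval, constant factors in the count or in $X$ are harmless.

**Proof of Theorem 2.** Let $n_0=\min A<0$, and choose a power $\Lambda$ of $\ell$ that does not divide $n_0$. Using Lemma 1, replace $f$ by $f_{n_0,\Lambda}$ and enlarge $N$. The new set $A$ is contained in the old one, still has minimum $n_0$, and contains no multiple of $\Lambda$.

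Let $M$ be admissible and $\sigma$ any pattern modulo $M$. In $S_\sigma\bmod\ell$, the summand $D=1$ begins with a nonzero multiple of $q^{Mn_0}$. Every other summand has order at least $n_0D'/D>Mn_0$. So $S_\sigma\not\equiv0$. By Lemma 4 every pattern occurs, and Theorem 4 applies. ∎

**Proof of Theorem 1.** The series
$$f_0=\frac1{\eta(24z)}=\sum_{n\ge0}p(n)q^{24n-1}$$
is a form of weight $-1/2$. The operator $U_{25}:\sum a(n)q^n\mapsto\sum a(25n)q^n$ preserves forms, after enlarging the level [Sh, §1]. So
$$f_0|U_{25}-f_0=-q^{-1}+\sum_{n\ge1}\big(p(25n-1)-p(n)\big)q^{24n-1}$$
satisfies the hypothesis of Theorem 2 for every $\ell$.

If $p(25n-1)\not\equiv p(n)\pmod\ell$, at least one of these two values is not congruent to $r$. Each argument of $p$ arises from at most two values of $n$. This proves the main assertion.

For a progression $b\bmod t$ and $\ell\in\{2,3\}$, take $f=(f_0)_{24b-1,\,24t}$, with a level $N$ divisible by $24t$. All its exponents are prime to $\ell$. Radu [R] proved that for $\ell\in\{2,3\}$ every arithmetic progression contains an $n$ with $\ell\nmid p(n)$. By the Chinese remainder theorem, every pattern modulo every admissible $m$ therefore occurs in $A$. Apply Theorem 4 with $\Lambda=\ell$. ∎

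**Proof of Theorem 3.** Take $f=\theta^3=\sum r_3(n)q^n$ and $N=8$. Let $\mathcal P$ consist of the primes $p\equiv1\pmod8$ with $p\equiv2\pmod\ell$.

For a squarefree product $m$ of such primes, the constant term of $S_\sigma$ is $\prod_{p\mid m}(p^{-1}+\sigma_p)$. This is nonzero modulo $\ell$ because $\ell\ge5$. By Lemma 4, $f_{r,m}\not\equiv0$ for some $r$ of pattern $\sigma$.

Thus $f_{r,m}^2$ is a nonzero holomorphic form modulo $\ell$, of weight $3$ and level prime to $\ell$. Katz [K2] proved that $q\,d/dq$ is injective on such forms in weights $1,\dots,\ell-2$. So $f_{r,m}\bmod\ell$ has an exponent prime to $\ell$, and Theorem 4 applies with $\Lambda=\ell$.

Gauss's formula $r_3(n)=12H(4n)-24H(n)$, with $H$ the Hurwitz class number, shows that $r_3(n)$ is an integer multiple of the class number of $\mathbb Q(\sqrt{-n})$. Every positive element of $A$ is therefore $Ds^2$ with $D\in\mathcal D$. Hence
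$$\sqrt X\,E_c(X)\le\#(A\cap[1,X])\le\sqrt X\sum_{D\in\mathcal D,\ D\le X}D^{-1/2}.$$

Finally, suppose $\#(\mathcal D\cap[1,X])<\sqrt X\,E_c(X)$ for all large $X$. Partial summation would bound the last sum by $O(E_c(X)\log X)$. This contradicts the inequality just proved, applied with a slightly larger $c$. ∎
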